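\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\bbZ{\mathbb Z}
\newcommand\bbC{\mathbb C}
\newcommand\cF{\mathcal F}
\newcommand\cZ{\mathcal Z}
\newcommand\gL{\Lambda}
\newcommand\gz{\zeta}
\newcommand\go{\omega}
\newcommand\gs{\sigma}
\newcommand\gd{\delta}
\newcommand\dd{\,\mathrm d}

\title{Maximal fluctuations of planar internal DLA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The boundary of an internal DLA cluster of $\pi r^2$ particles in $\bbZ^2$
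is known to deviate from the circle of radius $r$ by at most a constant
times $\log r$, and by at least a constant times $\sqrt{\log r}$. We show
that the upper bound has the right order, and we find the constant: with
high probability, both the inner and the outer error equal
$\pi^{-1/2}\log r+O(\sqrt{\log r\log\log r})$. Almost surely, each error
divided by $\log r$ has lower limit $\sqrt{1/\pi}$ and upper limit
$\sqrt{2/\pi}$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

In internal diffusion limited aggregation (internal DLA), particles are
released one at a time from the origin of a lattice. Each performs a simple
random walk until it finds a vacant site, and stays there. The occupied
sites form a cluster that soon looks like a ball, and we ask how far its
boundary strays from a sphere. The model is due to Meakin and Deutch
\cite{MD} and Diaconis and Fulton \cite{DF}. Precise definitions are given
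in Section~\ref{S:idla}, and \cite{LP} is a survey.

Lawler, Bramson and Griffeath \cite{LBG} proved that a cluster with the
volume of a ball of radius $r$ has inradius and outradius $r+o(r)$. Lawler
\cite{Lawler} reduced the error to $r^{1/3}$ times logarithms, and Asselah
and Gaudilli\`ere \cite{AG1} to $\log^2r$. Then Jerison, Levine and
Sheffield \cite{JLS1,JLS2} and, independently, Asselah and Gaudilli\`ere
\cite{AG2} obtained the bounds $O(\log r)$ in the plane and
$O(\sqrt{\log r})$ in higher dimensions. In the other direction, Asselah and
Gaudilli\`ere \cite{AG3} showed that errors of order $\sqrt{\log r}$ occur in
every dimension from two on. This determines the order in dimensions three
and higher.

For the plane, as far as we know, the gap between $\sqrt{\log r}$ and
$\log r$ has remained open. There are good reasons to expect $\log r$. It is
what simulations show \cite{FL}. Moreover, Jerison, Levine and Sheffield
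\cite{JLS3} proved that macroscopic averages of the fluctuations converge to
a logarithmically correlated Gaussian field. That theorem, however, concerns
finitely many fixed test functions, whereas the maximum depends on about
$\log r$ scales and on events of polynomially small probability.

We close the gap and determine the leading constant. The inner and outer
errors are both asymptotic to $\pi^{-1/2}\log r$ in probability
(Theorem~\ref{T1}), and the best constant in the almost sure bound of
\cite{JLS1} is $\sqrt{2/\pi}$ (Theorem~\ref{T2}). We also show that the
boundary is much smoother locally than globally (Theorem~\ref{T3}).

Our approach resembles the way Janson \cite{Janson}, following among others
Bai and Hu \cite{BH}, analyses a P\'olya urn. Each draw is credited with its
direct effect together with its expected effect through all later draws.
These contributions are orthogonal, and in a critical urn every scale of
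time contributes equally to the variance. Internal DLA has the same
structure. A particle that settles at $x$ forces a later particle to walk on
from $x$, so its expected effect on the final boundary is given by a Poisson
kernel. The plane is the critical case. The resulting additive martingales
are those of \cite{JLS1,JLS3}. We use them mostly in a multiplicative form,
Lemma~\ref{Lprod}, in which the usual quadratic variation is replaced by a
sum over the cluster. This sum can be evaluated up to a bounded error.

Several other ideas are borrowed. Testing for a hole by a Green function
with its pole at the hole goes back to \cite{LBG}, and was combined with
exponential moments in \cite{AG1,AG2}. The deduction of an outer bound from
an inner bound and an estimate for thin tentacles is the scheme of
\cite{JLS1}. In both steps we subtract a second kernel, which cancels the
large scales; this is what preserves the constant. The lower bound uses
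exponential weights, a barrier, and the removal of the coarsest scales. These
are standard tools for logarithmically correlated fields, see for example
\cite{BDG,Kistler,Berestycki}.

Section~\ref{S:idla} contains definitions and the results that we quote.
The theorems are stated in Section~\ref{S:results} and proved in
Sections~\ref{S:first}--\ref{S:pf}. Section~\ref{S:ex} gives two
applications, and Section~\ref{S:further} explains informally where the
constants come from.

\begin{problem}
Our error term is too large to reveal the second order. Is each error equal
to $\pi^{-1/2}(\log r-\frac34\log\log r)$ plus a tight random variable, as
the analogy with branching random walk suggests?
\end{problem}

\section{Internal DLA}\label{S:idla}

\subsection{Definition and known bounds}

Let $A_0:=\emptyset$. Given $A_{n-1}$, run an independent simple random walk
on $\bbZ^2$ from $0$, let $X_n$ be the first site outside $A_{n-1}$ that it
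visits, and put $A_n:=A_{n-1}\cup\{X_n\}$. Let $r_n:=\sqrt{n/\pi}$. The
\emph{outer} and \emph{inner errors} are
\begin{equation}
 \gd_n^+:=\max_{x\in A_n}|x|-r_n,\qquad
 \gd_n^-:=r_n-\min_{x\in\bbZ^2\setminus A_n}|x|.
\end{equation}
We use two results of Jerison, Levine and Sheffield. The first is their
main theorem, in the quantitative form that they prove.

\begin{theorem}[{\cite[Theorem 1]{JLS1}}]\label{TA}
For every $\gamma>0$ there is a constant $a$ such that
$\P\bigl(\max(\gd_n^+,\gd_n^-)>a\log r_n\bigr)\le r_n^{-\gamma}$ for all
large $n$.
\end{theorem}

\begin{theorem}[{\cite[Lemma A]{JLS1}}]\label{TB}
There are constants $b_0,c_0,C_0>0$ such that for all $n$, all $m\ge2$ and
all $z\in\bbZ^2$ with $|z|>m$,
\begin{equation*}
 \P\bigl(z\in A_n,\ |A_n\cap B(z,m)|\le b_0m^2\bigr)
 \le C_0e^{-c_0m^2/\log m},
\end{equation*}
where $B(z,m)$ is the disc with centre $z$ and radius $m$.
\end{theorem}

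\subsection{Notation}

We regard $\bbZ^2$ as a subset of $\bbC$, and write
$D_s:=\{x\in\bbZ^2:|x|<s\}$. The letter $\go$ denotes a complex number of
modulus $1$, and $\gs$ a sign $\pm1$. Let $\cF_n$ be generated by
$X_1,\dots,X_n$, and let
\begin{equation}
 \psi(r):=\sqrt{\log r\,\log\log r}.
\end{equation}

For $f$ on $\bbZ^2$, let $\Delta f(x)$ be the mean of $f$ over the four
neighbours of $x$, minus $f(x)$. We call $f$ harmonic, subharmonic or
superharmonic at $x$ if $\Delta f(x)$ is $=0$, $\ge0$ or $\le0$. The
potential kernel $g$ satisfies $\Delta g=\mathbf 1_{\{0\}}$ and, for a
constant $\kappa$,
\begin{equation}\label{g}
 g(x)=\tfrac2\pi\log|x|+\kappa+O(|x|^{-2}),
\end{equation}
see \cite[Theorem 4.4.4]{LL}. For $w\in\bbC$, let $g_w(x)$ be the bilinear
interpolation, in $w$, of the values $g(x-w')$ at the corners $w'$ of a
lattice square containing $w$. The interpolation weights are nonnegative and
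have barycentre $w$. Hence \eqref{g} and Taylor's formula give
\begin{equation}\label{gw}
 g_w(x)=\tfrac2\pi\log\bigl(|x-w|\vee1\bigr)+\kappa
 +O\bigl((1+|x-w|)^{-2}\bigr).
\end{equation}

In the proofs, $\gamma\ge3$ is fixed, $R$ is a sufficiently large parameter,
and
\begin{equation}
 \gL:=\log R,\qquad k:=\psi(R)=\sqrt{\gL\log\gL},\qquad L:=\gL^3 .
\end{equation}
Positive constants $c,C$, and those implicit in $O(\cdot)$, may depend on
$\gamma$ and may change from line to line. We say that $A_n$ is \emph{round}
if $\max(\gd_n^+,\gd_n^-)\le a\gL$. Let $T$ be the first $n$ with
$R/2\le r_n\le2R$ such that $A_n$ is not round, and $T:=\infty$ if there is
none. By Theorem~\ref{TA} and a union bound, we can fix $a=a(\gamma)$ so that
\begin{equation}\label{T}
 \P(T<\infty)\le R^{-\gamma}.
\end{equation}

\section{Main results}\label{S:results}

Each statement about $\gd_n^\pm$ holds for both signs. The proofs are
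completed in Section~\ref{S:pf}.

\begin{theorem}\label{T1}
There is a constant $C$ such that, for all large $n$,
\begin{equation}\label{t1}
 \P\Bigl(\Bigl|\gd_n^\pm-\frac{\log r_n}{\sqrt\pi}\Bigr|>C\psi(r_n)\Bigr)
 \le e^{-\psi(r_n)}.
\end{equation}
Moreover, $\E\gd_n^\pm=\pi^{-1/2}\log r_n+O(\psi(r_n))$.
\end{theorem}

\begin{theorem}\label{T2}
There is a constant $C$ such that almost surely, for all large $n$,
\begin{gather}
 \gd_n^\pm\ge\sqrt{1/\pi}\,\log r_n-C\psi(r_n),\label{t2a}\\
 \Bigl|\max_{j\le n}\gd_j^\pm-\sqrt{2/\pi}\,\log r_n\Bigr|\le C\psi(r_n).
 \label{t2b}
\end{gather}
Furthermore, almost surely,
\begin{equation}\label{t2c}
 \liminf_{n\to\infty}\frac{\gd_n^\pm}{\log r_n}=\sqrt{\frac1\pi},\qquad
 \limsup_{n\to\infty}\frac{\gd_n^\pm}{\log r_n}=\sqrt{\frac2\pi}.
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{t2a}, errors of order $\log r_n$ are present at \emph{every} large
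time. Exceptional times increase them by a factor $\sqrt2$, but by no more.
\end{remark}

The last theorem shows that the extreme points do not belong to narrow spikes
or crevices of length comparable to $\log r_n$.

\begin{theorem}\label{T3}
For every $\gamma>0$ there is a constant $C$ such that the following holds
with probability $1-O(r_n^{-\gamma})$. If $x\in A_n$,
$x'\in\bbZ^2\setminus A_n$ and $|x-x'|\le\log^2r_n$, then
$|x|\le|x'|+C\psi(r_n)$.
\end{theorem}

\section{Proofs, first steps}\label{S:first}

The $n$-th walk stays in the finite set $A_{n-1}$ until it stops at $X_n$.
Thus, by optional stopping, if $f$ is harmonic on $A_{n-1}$, then
\begin{equation}\label{stop}
 \E\bigl(f(X_n)\mid\cF_{n-1}\bigr)=f(0).
\end{equation}
If $f$ is superharmonic on $A_{n-1}$, then \eqref{stop} holds with $\le$.

We next define the function that measures the effect of a particle. For
$\gz=|\gz|\go$, the Poisson kernel is
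\begin{equation}\label{P}
 P_\gz(x):=\frac{|\gz|^2-|x|^2}{2\pi|\gz|\,|\gz-x|^2}
 =\frac1\pi\Re\frac{\go}{\gz-x}-\frac1{2\pi|\gz|}.
\end{equation}
For $|x|<|\gz|$ it has the expansion
\begin{equation}\label{Pser}
 P_\gz(x)=\frac1{2\pi|\gz|}\Bigl(1+2\Re\sum_{j\ge1}(x/\gz)^j\Bigr).
\end{equation}
Let $\gz^\pm:=\gz\pm k\go$. Averaging over the segment between these points
gives
\begin{equation}\label{G}
 G_\gz(x):=\frac1{2k}\int_{-k}^kP_{\gz+s\go}(x)\dd s
 =\frac1{2\pi k}\log\frac{|x-\gz^+|}{|x-\gz^-|}-c_\gz,
\end{equation}
where $c_\gz:=\frac1{4\pi k}\log\frac{|\gz|+k}{|\gz|-k}$. The lattice version
of $G_\gz$ is
\begin{equation}\label{H}
 H_\gz(x):=\frac1{4k}\bigl(g_{\gz^+}(x)-g_{\gz^-}(x)\bigr)-c_\gz .
\end{equation}
It is harmonic outside the set $\Pi_\gz$ of sites within distance $2$ of
$\gz^+$ or $\gz^-$. If $\gz^-\in\bbZ^2$, it is subharmonic at every site
other than $\gz^-$.

Define
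\begin{equation}\label{M}
 M_\gz(n):=\sum_{j=1}^n\bigl(H_\gz(X_j)-H_\gz(0)\bigr)
 =\sum_{x\in A_n}H_\gz(x)-\pi r_n^2H_\gz(0).
\end{equation}
By \eqref{stop}, the terms in the first sum are martingale differences until
the cluster meets $\Pi_\gz$. The second expression is a weighted average of
the displacement of the boundary. We therefore call
\begin{equation}\label{mu}
 \mu_n(\go):=M_{(r_n+L)\go}(n)
\end{equation}
the \emph{smoothed height} in the direction $\go$. We will show that the
boundary lies within $O(k)$ of the curve with polar radius
$r_n+\mu_n(\go)$, and then find the extreme values of $\mu_n$.

Both steps use the following multiplicative version of \eqref{M}.

\begin{lemma}\label{Lprod}
Let $S\subset\bbZ^2$, and let $f$ be superharmonic outside $S$, with
$|f|\le\frac12$ everywhere. Then
\begin{equation}\label{prod}
 \E\Bigl(\mathbf 1\{A_n\cap S=\emptyset\}
 \prod_{x\in A_n}\frac{1+f(x)}{1+f(0)}\Bigr)\le1.
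\end{equation}
Consequently, for every $\lambda>0$,
\begin{equation}\label{tail}
 \P\Bigl(A_n\cap S=\emptyset,\
 \sum_{x\in A_n}\bigl(f(x)-f(0)\bigr)\ge\sum_{x\in A_n}f(x)^2+\lambda\Bigr)
 \le e^{-\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{stop} for superharmonic functions, the random variable in
\eqref{prod} is a nonnegative supermartingale in $n$, and it starts at $1$.
For \eqref{tail}, use Markov's inequality and
$t-t^2\le\log(1+t)\le t$ for $|t|\le\frac12$.
\end{proof}

\section{Estimates of harmonic functions}\label{S:harm}

This section is deterministic. We assume that $R/2\le|\gz|,|\gz'|\le3R$ and,
unless otherwise stated, that $x\in D_{3R}$. We write
\begin{equation*}
 d:=|x-\gz|,\qquad y:=|\gz|-|x|,
\end{equation*}
so that $|y|\le d\le6R$. An annulus $\mathcal A$ of width $\ell\ge1$ centred
at $0$ has $O(\ell t)$ lattice points in any disc of radius $t\ge1$. Hence
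\begin{equation}\label{count}
 \sum_{x\in\mathcal A,\ d\ge t}d^{-2}\le C\ell/t.
\end{equation}

\begin{lemma}\label{Lpoint}
\begin{enumerate}
\item[(i)] $|H_\gz|\le(\log k)/k$ on all of $\bbZ^2$. Moreover,
$\sum_{d\le2k}|H_\gz(x)|\le Ck$ and $\sum_{d\le2k}H_\gz(x)^2\le C$.
\item[(ii)] If $d\ge2k$, then
\begin{gather*}
 |H_\gz(x)-G_\gz(x)|\le\frac C{kd^2},\qquad
 |H_\gz(x)-P_\gz(x)|\le\frac{Ck}{d^2},\\
 |H_\gz(x)|\le\frac{C(|y|+k)}{d^2}\le\frac Cd.
\end{gather*}
\item[(iii)] If $|y|\ge2k$, then $H_\gz(x)$ has the sign of $y$, and
$|H_\gz(x)|\ge c|y|/d^2$.
\item[(iv)] If $|\gz-\gz'|\le2L$ and $d\ge2|\gz-\gz'|+4k$, then
\begin{equation*}
 |H_\gz(x)-H_{\gz'}(x)|\le C(|\gz-\gz'|+k)/d^2.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{gw} and $c_\gz=O(1/R)$, we have on all of $\bbZ^2$
\begin{equation*}
 H_\gz(x)=\frac1{2\pi k}\log\frac{|x-\gz^+|\vee1}{|x-\gz^-|\vee1}+O(1/k).
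\end{equation*}
The ratio lies between $1/(2k+1)$ and $2k+1$, which gives the first claim in
(i). For $d\le2k$, the same formula gives
$|H_\gz(x)|\le\frac Ck\sum_\pm\log\bigl(6k/(|x-\gz^\pm|\vee1)\bigr)$, and the
other two claims follow by summation.

If $d\ge2k$, every point of the segment $[\gz^-,\gz^+]$ is at a distance
between $d/2$ and $2d$ from $x$. The first bound in (ii) is then immediate
from \eqref{gw}. The second expression in \eqref{P} shows that the gradient
of $P_\gz(x)$ with respect to $\gz$ is $O(d^{-2})$. This gives the second
bound in (ii), and also (iv). The first expression in \eqref{P} shows that
$P_{\gz+s\go}(x)$ lies between two positive constant multiples of
$(y+s)/d^2$ for $|s|\le k$. Together with the bound on $H_\gz-G_\gz$, this
gives the rest of (ii) and (iii).
\end{proof}

In particular, $H_\gz(0)=1/(2\pi|\gz|)+O(k/R^2)$. Hence, if
$s-r=O(\gL)$ and $|\gz|-r=O(L)$, then
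\begin{equation}\label{area}
 \pi(s^2-r^2)H_\gz(0)=s-r+O(1).
\end{equation}
Since $\sum_{d\ge2k}d^{-2}=O(\gL)$ and $\gL/k\le k$, we also have
\begin{equation}\label{HG}
 \sum_{d\ge2k}|H_\gz(x)-G_\gz(x)|+R^2|H_\gz(0)-G_\gz(0)|\le Ck.
\end{equation}

\begin{lemma}\label{Lsum}
If $R/4\le s\le|\gz|-2k$, then
\begin{align}
 \sum_{x\in D_s}H_\gz(x)&=\pi s^2H_\gz(0)+O(k),\label{mean}\\
 \sum_{x\in D_s}H_\gz(x)^2&=\frac1{2\pi}\log\frac R{|\gz|-s}+O(1).
 \label{square}
\end{align}
Furthermore,
\begin{equation}\label{pos}
 \sum_{x\in D_{3R}}\bigl(H_\gz(x)\vee0\bigr)\le\pi|\gz|^2H_\gz(0)+Ck,
\end{equation}
and if $|\gz-\gz'|\le2L$, then
\begin{equation}\label{diff}
 \sum_{x\in D_{3R}}\bigl(H_\gz(x)-H_{\gz'}(x)\bigr)^2\le C\log\gL.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{HG}, it suffices to prove \eqref{mean} for $G_\gz$. The second
derivatives of $G_\gz$ are $O(d^{-3})$. Replacing each $G_\gz(x)$ by the
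integral over the unit square centred at $x$ thus causes a total error
$O(1/k)$. The union of these squares differs from $B(0,s)$ only within
distance $1$ of the circle of radius $s$. There $G_\gz$ is positive and has
mean $G_\gz(0)=O(1/R)$ on each circle centred at $0$, so this difference
contributes $O(1)$. Finally, the integral of $G_\gz$ over $B(0,s)$ is
$\pi s^2G_\gz(0)$.

For \eqref{square}, Lemma~\ref{Lpoint}(ii) gives
$|H_\gz^2-P_\gz^2|\le Ck/d^3$, and the gradient of $P_\gz^2$ is $O(d^{-3})$.
Using \eqref{count} near the circle, we see that the sum differs by $O(1)$
from the integral of $P_\gz^2$ over $B(0,s)$. By \eqref{Pser} and Parseval's
identity, this integral equals
\begin{equation*}
 \frac1{2\pi}\Bigl(\log\frac1{1-q}-\frac q2\Bigr),\qquad q:=s^2/|\gz|^2.
\end{equation*}

For \eqref{pos}, the sites with $y>2k$ are handled by \eqref{mean}, and those
with $y\le-2k$ contribute nothing, by Lemma~\ref{Lpoint}(iii). The remaining
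annulus contributes $O(k)$ by Lemma~\ref{Lpoint}(i),(ii) and \eqref{count}.

For \eqref{diff}, the sites with $d\le10L$ contribute $O(\log L)$ by
Lemma~\ref{Lpoint}(i),(ii), applied to both functions. The others contribute
$O(L^2\sum_{d>10L}d^{-4})=O(1)$ by Lemma~\ref{Lpoint}(iv).
\end{proof}

\begin{lemma}\label{Lround}
Suppose that $A_n$ is round, $R/2\le r_n\le2R$ and $|\gz|\ge r_n+L$.
\begin{enumerate}
\item[(i)] $|M_\gz(n)|\le C\gL$.
\item[(ii)] Uniformly for $|b|\le6$,
\begin{equation*}
 \log\prod_{x\in A_n}\frac{1+bH_\gz(x)}{1+bH_\gz(0)}
 =bM_\gz(n)-\frac{b^2}{4\pi}\log\frac R{|\gz|-r_n}+O(1).
\end{equation*}
\item[(iii)] If $|\go-\go'|\le4\gL^2/R$, then
$|\mu_n(\go)-\mu_n(\go')|\le Ck$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $D_s\subset A_n\subset D_{s'}$ with $s:=r_n-a\gL$ and
$s':=r_n+a\gL+1$, and $H_\gz>0$ on $D_{s'}$. So (i) follows from \eqref{M}
and \eqref{mean}. In the same way, \eqref{square} gives
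\begin{equation*}
 \sum_{x\in A_n}H_\gz(x)^2=\frac1{2\pi}\log\frac R{|\gz|-r_n}+O(1).
\end{equation*}
Since $\sum_{x\in A_n}|H_\gz(x)|^3=O(1)$ and $nH_\gz(0)^2=O(1)$, a Taylor
expansion of the logarithm gives (ii).

For (iii), let $\gz:=(r_n+L)\go$ and $\gz':=(r_n+L)\go'$. By \eqref{mean}
and \eqref{area},
\begin{equation*}
 \mu_n(\go)=s-r_n+\sum_{x\in A_n\setminus D_s}H_\gz(x)+O(k),
\end{equation*}
and similarly for $\go'$. The set $A_n\setminus D_s$ lies in an annulus of
width $O(\gL)$, at distance at least $L/2$ from $\gz$. By
Lemma~\ref{Lpoint}(iv) and \eqref{count}, the two sums differ by
$O(\gL^2\cdot\gL/L)=O(1)$.
\end{proof}

Part (iii) applies to the directions of any two points $x,x'$ with
$|x|\ge R/2$ and $|x-x'|\le\gL^2$.

\section{Completions of the proofs}\label{S:pf}

We first compare the cluster with its smoothed height. Let
$\beta_0:=k/(4\log k)$. Then $|\beta_0H_\gz|\le\frac14$ by
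Lemma~\ref{Lpoint}(i), and
\begin{equation}\label{beta0}
 \beta_0\log\gL\le k,\qquad \gL/\beta_0\le4k.
\end{equation}

\begin{lemma}\label{Lhole}
There is a constant $C_1$ such that, with probability $1-O(R^{-\gamma})$,
for all $n$ with $R\le r_n\le2R$ and all $z\in\bbZ^2\setminus A_n$,
\begin{equation}\label{hole}
 |z|\ge r_n+\mu_n(z/|z|)-C_1k.
\end{equation}
\end{lemma}

\begin{proof}
We work on the event $T=\infty$. By roundness and Lemma~\ref{Lround}(i), only
sites with $|z|-r_n=O(\gL)$ need to be considered. Fix such a pair $(n,z)$.
Let $\go:=z/|z|$, $\gz:=(r_n+L)\go$ and $\gz':=z+k\go$. Then
$(\gz')^-=z$, so $H_{\gz'}$ is subharmonic outside $\{z\}$, and hence so is
$\widetilde H:=H_{\gz'}\vee0$. Thus Lemma~\ref{Lprod} applies to
\begin{equation*}
 f:=\beta_0(H_\gz-\widetilde H),\qquad S:=\Pi_\gz\cup\{z\}.
\end{equation*}
If $z\notin A_n$, then $A_n\cap S=\emptyset$, since $A_n$ is round.

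By \eqref{pos} and \eqref{area},
\begin{equation*}
 \sum_{x\in A_n}\widetilde H(x)-n\widetilde H(0)
 \le\pi\bigl(|\gz'|^2-r_n^2\bigr)H_{\gz'}(0)+Ck\le|z|-r_n+Ck.
\end{equation*}
Consequently,
\begin{equation}\label{hole1}
 \sum_{x\in A_n}\bigl(f(x)-f(0)\bigr)
 \ge\beta_0\bigl(r_n+\mu_n(\go)-|z|-Ck\bigr).
\end{equation}

By Lemma~\ref{Lpoint}(iii), the sites of $A_n$ where
$\widetilde H\ne H_{\gz'}$ lie in an annulus of width $O(\gL)$. The sum of
$H_{\gz'}^2$ over this annulus is $O(\log\gL)$: use
Lemma~\ref{Lpoint}(i),(ii) within distance $\gL$ of $\gz'$, and
\eqref{count} further away. Together with \eqref{diff}, this yields
\begin{equation}\label{hole2}
 \sum_{x\in A_n}f(x)^2\le C\beta_0^2\log\gL .
\end{equation}

Now use \eqref{tail} with $\lambda:=(\gamma+4)\gL$. By \eqref{hole1},
\eqref{hole2} and \eqref{beta0}, for a suitable $C_1$ the probability that
$T=\infty$, $z\notin A_n$ and \eqref{hole} fails is at most $R^{-\gamma-4}$.
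There are $O(R^4)$ pairs $(n,z)$, and \eqref{T} completes the proof.
\end{proof}

\begin{lemma}\label{Ltent}
There is a constant $C_2$ such that, with probability $1-O(R^{-\gamma})$,
for all $n$ with $R\le r_n\le2R$ and all $z\in A_n\setminus\{0\}$,
\begin{equation}\label{tent}
 |z|\le r_n+\mu_n(z/|z|)+C_2k+1.
\end{equation}
\end{lemma}

\begin{proof}
Consider the triples $(n,z,m)$ with $R\le r_n\le2R$, $z\in\bbZ^2$,
$|z|-r_n=O(\gL)$, and $m$ an integer with $C_2k\le m=O(\gL)$. There are
$O(R^4)$ of them. For each, put $\go:=z/|z|$, $\gz:=(r_n+L)\go$ and
$\gz':=z+m\go$. With probability $1-O(R^{-\gamma})$, we have $T=\infty$, the
conclusion of Lemma~\ref{Lhole} holds, and for every triple:
\begin{enumerate}
\item[(a)] if $z\in A_n$, then $|A_n\cap B(z,m)|>b_0m^2$;
\item[(b)] if $A_n\cap\Pi_{\gz'}=\emptyset$, then
$M_{\gz'}(n)\le\mu_n(\go)+C_3k$.
\end{enumerate}
Indeed, (a) follows from Theorem~\ref{TB} when $C_2$ is large, since
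$m^2/\log m\ge C_2^2\gL$. For (b), apply \eqref{tail} with
$f:=\beta_0(H_{\gz'}-H_\gz)$, $S:=\Pi_\gz\cup\Pi_{\gz'}$ and
$\lambda:=(\gamma+4)\gL$, and use \eqref{diff} and \eqref{beta0}. The
constant $C_3$ does not depend on $C_2$, and neither do the constants below.

Assume that all these events occur, and fix $n$. Let $z$ maximize
\begin{equation*}
 e(x):=|x|-r_n-\mu_n(x/|x|)
\end{equation*}
over $A_n\setminus\{0\}$, and let $m:=\lfloor e(z)\rfloor$. Suppose that
$m\ge C_2k$. By roundness and Lemma~\ref{Lround}(i), $(n,z,m)$ is one of our
triples. We show that (b) is violated.

Let $U:=B(z,\gL^2)$. By Lemma~\ref{Lround}(iii), there is a constant $C_4$
such that $|\mu_n(x/|x|)-\mu_n(\go)|\le C_4k$ for $x\in U$. This has two
consequences. First, by the choice of $z$, every $x\in A_n\cap U$ has
$|x|\le|z|+C_4k$. If $C_2$ is large, it follows that
\begin{equation*}
 |\gz'|-|x|\ge m/2\ge2k,\qquad x\in A_n\cap U.
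\end{equation*}
Hence $A_n\cap\Pi_{\gz'}=\emptyset$. Moreover, by Lemma~\ref{Lpoint}(iii),
$H_{\gz'}>0$ on $A_n\cap U$ and $H_{\gz'}\ge c/m$ on $A_n\cap B(z,m)$.
Secondly, with
\begin{equation*}
 s:=r_n+\mu_n(\go)-(C_1+C_4)k,
\end{equation*}
Lemma~\ref{Lhole} gives $D_s\cap U\subset A_n$. Note that $B(z,m)$ is
disjoint from $D_s$, because $|z|-m\ge r_n+\mu_n(\go)$.

The symmetric difference of $A_n$ and $D_s$ lies in an annulus of width
$O(\gL)$, on which $|\gz'|-|x|=O(\gL)$. By Lemma~\ref{Lpoint}(ii) and
\eqref{count}, the sum of $|H_{\gz'}|$ over its part outside $U$ is
$O(\gL\cdot\gL/\gL^2)=O(1)$. Using (a), we obtain
\begin{equation*}
 \sum_{x\in A_n}H_{\gz'}(x)\ge\sum_{x\in D_s}H_{\gz'}(x)+cb_0m-C.
\end{equation*}
By \eqref{mean} and \eqref{area}, therefore,
\begin{equation*}
 M_{\gz'}(n)\ge s-r_n+cb_0m-Ck\ge\mu_n(\go)+cb_0m-C_5k.
\end{equation*}
This contradicts (b) if $cb_0C_2>C_3+C_5$. Hence $m<C_2k$, which proves
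\eqref{tent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Take $R:=r_n$, and combine \eqref{tent} for $x$, \eqref{hole} for $x'$, and
Lemma~\ref{Lround}(iii).
\end{proof}

The two lemmas also show that, with probability $1-O(R^{-\gamma})$,
\begin{equation}\label{reduce}
 \bigl|\gd_n^\gs-\max_\go\gs\mu_n(\go)\bigr|\le Ck
 \qquad\text{for $R\le r_n\le2R$ and $\gs=\pm1$}.
\end{equation}
The upper bound on $\gd_n^\gs$ is immediate. For the lower bound, let $C'$
be a large constant. By Lemma~\ref{Lround}(iii), for every $\go$ a site
nearest to $(r_n+\mu_n(\go)-C'k)\go$ is occupied, and a site nearest to
$(r_n+\mu_n(\go)+C'k)\go$ is vacant.

It remains to find the extreme values of $\mu_n$. We treat a single time and
a range of times together, and distinguish the two cases by a parameter
$\nu\in\{1,2\}$. Put
\begin{equation}\label{beta}
 \beta:=2\sqrt{\pi\nu},\qquad\text{so that}\qquad
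 \frac{\beta^2}{4\pi}=\nu,\quad\frac\beta{2\pi}=\sqrt{\frac\nu\pi}.
\end{equation}

\begin{lemma}\label{Lupper}
Each of the following holds with probability $1-O(e^{-2k})$.
\begin{enumerate}
\item[(i)] If $R=r_N$, then $\gd_N^\pm\le\sqrt{1/\pi}\,\gL+Ck$.
\item[(ii)] $\gd_n^\pm\le\sqrt{2/\pi}\,\gL+Ck$ for all $n$ with
$R\le r_n\le2R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{prod} with $\gz:=(r_n+L)\go$, $f:=\gs\beta H_\gz$ and
$S:=\Pi_\gz$. By Lemma~\ref{Lround}(ii) and Markov's inequality,
\begin{equation}\label{up}
 \P\bigl(T=\infty,\ \gs\beta\mu_n(\go)\ge2\nu\gL+2k\bigr)
 \le CR^{-\nu}e^{-2k}.
\end{equation}
Note that $2\nu/\beta=\sqrt{\nu/\pi}$. By Lemma~\ref{Lround}(iii), it is
enough to consider $O(R)$ equally spaced directions. Now (i) follows from
\eqref{up} with $\nu=1$, a union bound and \eqref{reduce}.

For (ii), choose $O(R)$ times in the given range, including the first and the
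last, such that consecutive radii differ by at most $1$. Since the clusters
increase, it suffices to bound $\gd_n^\pm$ at these times. Use \eqref{up}
with $\nu=2$ in the same way.
\end{proof}

\begin{lemma}\label{Llower}
Let $\gs=\pm1$.
\begin{enumerate}
\item[(i)] If $R=r_N$, then with probability $1-O(R^{-\gamma})$,
\begin{equation*}
 \max_\go\gs\mu_N(\go)\ge\sqrt{1/\pi}\,\gL-Ck.
\end{equation*}
\item[(ii)] With probability $1-O(e^{-2k})$, there is $N$ with
$R\le r_N\le2R$ and
\begin{equation*}
 \max_\go\gs\mu_N(\go)\ge\sqrt{2/\pi}\,\gL-Ck.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu:=1$ in (i) and $\nu:=2$ in (ii). Put
\begin{equation*}
 h:=Re^{-10k},\qquad n_0:=\lfloor\pi(R-h)^2\rfloor,\qquad
 p:=\lceil R/L\rceil,
\end{equation*}
and note that $h\ge\sqrt R$. In (i) there is one terminal time $N$. In (ii)
the terminal times are $N=\lceil\pi(R+iL)^2\rceil$ for the integers
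$0\le i\le h/L$. Let $\cZ_0$ be the set of points $\gz=(r_N+L)\go$, where $N$
is a terminal time and $\go^p=1$, and write $N_\gz$ for the terminal time of
$\gz$. Let $y_\gz(n):=|\gz|-r_n$. Then $h\le y_\gz(n_0)\le3h$ and
$y_\gz(N_\gz)=L$. We condition on $\cF_{n_0}$ and, by \eqref{T}, assume that
$T>n_0$.

\emph{Step 1: the first $n_0$ particles.}
We claim that the average of $M_\gz(n_0)$ over the $p$ points of $\cZ_0$ on
any one circle is $O(k)$. By \eqref{HG}, we may replace $H_\gz$ by $G_\gz$
in \eqref{M}. If $t\le3R$ and $t-|x|\ge h/2$, then \eqref{Pser} shows that
the average of $P_{t\go}(x)-P_{t\go}(0)$ over the $p$-th roots of unity is
$O\bigl((|x|/t)^p\bigr)=O(e^{-ch/L})$. The claim now follows from \eqref{G}.

Also $|M_\gz(n_0)|\le C\gL$, by Lemma~\ref{Lround}(i). Hence, for a suitable
$C_6$, the set
\begin{equation*}
 \cZ:=\{\gz\in\cZ_0:\gs M_\gz(n_0)\ge-C_6k\}
\end{equation*}
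contains at least a fraction $ck/\gL\ge1/\gL$ of $\cZ_0$. Thus
\begin{equation}\label{size}
 |\cZ|\ge\frac R{\gL L}\Bigl(\frac hL\Bigr)^{\nu-1}.
\end{equation}

\emph{Step 2: three martingales.}
For $\gz\in\cZ$ and $n_0\le n\le N_\gz$, let
\begin{equation*}
 Y_\gz(n):=\gs\bigl(M_\gz(n)-M_\gz(n_0)\bigr),\qquad
 v_\gz(n):=\frac1{2\pi}\log\frac{y_\gz(n_0)}{y_\gz(n)}\le\frac\gL{2\pi}.
\end{equation*}
Let $\tau_\gz$ be the minimum of $N_\gz$, $T$ and the first $n\ge n_0$ with
$|Y_\gz(n)-\beta v_\gz(n)|>k$. Let $\theta:=2\pi k/\gL=o(1)$. For
$b\in\{\beta-\theta,\beta,\beta+\theta\}$ and $n\ge n_0$, define
\begin{equation*}
 Z^b_\gz(n):=\prod_{n_0<j\le n\wedge\tau_\gz}
 \frac{1+\gs bH_\gz(X_j)}{1+\gs bH_\gz(0)},\qquad
 W^b(n):=\frac1{|\cZ|}\sum_{\gz\in\cZ}Z^b_\gz(n).
\end{equation*}
For $n_0<j\le\tau_\gz$ the cluster $A_{j-1}$ is round and avoids $\Pi_\gz$.
So by \eqref{stop}, these are positive martingales that start at $1$. By
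Lemma~\ref{Lround}(ii) at times $n$ and $n_0$,
\begin{equation}\label{logZ}
 \log Z_\gz^b(n)=bY_\gz(n)-\tfrac12b^2v_\gz(n)+O(1),
 \qquad n\le\tau_\gz,\ n<T.
\end{equation}
Since $b\beta-b^2/2\le\beta^2/2$ and $0<b<5.1$, this and \eqref{beta} give
\begin{equation}\label{Zmax}
 Z_\gz^b(n)\le e^{6k}\bigl(3h/y_\gz(n)\bigr)^\nu,\qquad n<\tau_\gz.
\end{equation}

\emph{Step 3: the martingales stay close to $1$.}
We estimate the contribution of each particle to the variance of $W^b$. Fix
$n>n_0$, and call $\gz$ \emph{active} if $\tau_\gz\ge n$; this is determined
by $\cF_{n-1}$. For active $\gz$, we have $|\gz|-|X_n|\ge L/2$, and thus
$H_\gz(X_n)>0$. Let
\begin{equation*}
 \xi_\gz:=\frac{Z_\gz^b(n-1)H_\gz(X_n)}{|\cZ|\,(1+\gs bH_\gz(0))}
\end{equation*}
if $\gz$ is active, and $\xi_\gz:=0$ otherwise. With
$\xi:=\sum_\gz\xi_\gz$, \eqref{stop} yields
\begin{gather}
 W^b(n)-W^b(n-1)=\gs b\bigl(\xi-\E(\xi\mid\cF_{n-1})\bigr),\label{incr}\\
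 \E(\xi_\gz\mid\cF_{n-1})\le\frac{CZ_\gz^b(n-1)}{|\cZ|R}.\label{Exi}
\end{gather}

The points of $\cZ_0$ on one circle have spacing of order $L$. Hence
Lemma~\ref{Lpoint}(ii) shows that the sum of $H_\gz(X_n)$ over the active
ones is at most
\begin{equation*}
 C\sum_{j\ge0}\frac y{y^2+j^2L^2}\le\frac CL,
\end{equation*}
where $y=|\gz|-|X_n|\ge L/2$. Let $\gz$ be active. The sum of
$y_{\gz'}(n)^{-\nu}$ over the circles with $|\gz'|\ge|\gz|$, one term for
each circle, is at most $C/(L^{\nu-1}y_\gz(n))$. Thus \eqref{size} and
\eqref{Zmax} give
\begin{equation}\label{key}
\begin{split}
 \sum_{\gz':\,|\gz'|\ge|\gz|}\xi_{\gz'}
 &\le C\,\frac{\gL L}R\Bigl(\frac Lh\Bigr)^{\nu-1}
 \cdot\frac{e^{6k}h^\nu}L\cdot\frac1{L^{\nu-1}y_\gz(n)}\\
 &=\frac{C\gL e^{-4k}}{y_\gz(n)}\le\frac{e^{-3k}}{y_\gz(n)}.
\end{split}
\end{equation}
In particular $\xi\le e^{-3k}/L$, so the increments of $W^b$ are bounded by
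$e^{-3k}$. Furthermore,
$\xi^2\le2\sum_\gz\xi_\gz\sum_{|\gz'|\ge|\gz|}\xi_{\gz'}$. Hence
\eqref{incr}--\eqref{key} yield
\begin{equation}\label{var}
 \E\bigl((W^b(n)-W^b(n-1))^2\mid\cF_{n-1}\bigr)
 \le\frac{Ce^{-3k}}{|\cZ|}\sum_{\gz:\,N_\gz\ge n}
 \frac{Z_\gz^b(n-1)}{R\,y_\gz(n)}.
\end{equation}
Since $r_n-r_{n-1}$ is of order $1/R$,
\begin{equation}\label{harm}
 \sum_{n_0<n\le N_\gz}\frac1{R\,y_\gz(n)}\le C\gL.
\end{equation}

The increments of $W^b$ are orthogonal, and each $Z_\gz^b$ has mean $1$. By
\eqref{var} and \eqref{harm}, the final value $W^b(\infty)$ thus has variance
$O(\gL e^{-3k})$. By Chebyshev's inequality,
\begin{equation}\label{close}
 \tfrac12\le W^b(\infty)\le\tfrac32\qquad\text{for all three values of $b$}
\end{equation}
with probability $1-O(e^{-2k})$.

In case (i) we need a better bound. Here $y_\gz(n)=y(n)$ does not depend on
$\gz$, so the right-hand side of \eqref{var} is
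$Ce^{-3k}W^b(n-1)/(Ry(n))$. Stop $W^b$ when it leaves $[\frac12,\frac32]$.
The conditional variances of the increments then sum to at most
$V:=C\gL e^{-3k}$. Freedman's inequality \cite{Freedman} states that a
martingale with increments bounded by $B$, and conditional variances summing
to at most $V$, moves a distance $t$ from its starting point with probability
at most $2\exp\bigl(-t^2/(2V+2Bt)\bigr)$. Hence \eqref{close} fails with
probability $O(\exp(-e^{2k}))=O(R^{-\gamma})$.

\emph{Step 4: conclusion.}
Assume that $T=\infty$ and that \eqref{close} holds. By \eqref{logZ}, at
time $\tau_\gz$,
\begin{equation*}
 \log\bigl(Z_\gz^{\beta\pm\theta}/Z_\gz^\beta\bigr)
 =\pm\theta(Y_\gz-\beta v_\gz)-\tfrac12\theta^2v_\gz+O(1).
\end{equation*}
If $|Y_\gz-\beta v_\gz|>k$ at this time, then for one of the two signs the
right-hand side is at least
\begin{equation*}
 \theta k-\frac{\theta^2\gL}{4\pi}-C=\pi\log\gL-C.
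\end{equation*}
If this happened for every $\gz\in\cZ$, we would have
\begin{equation*}
 W^\beta(\infty)\le
 C\gL^{-\pi}\bigl(W^{\beta+\theta}(\infty)+W^{\beta-\theta}(\infty)\bigr),
\end{equation*}
contrary to \eqref{close}. So some $\gz=(r_N+L)\go\in\cZ$ has $\tau_\gz=N$
and $Y_\gz(N)\ge\beta v_\gz(N)-k$. For this $\gz$,
\begin{equation*}
 \gs\mu_N(\go)=\gs M_\gz(n_0)+Y_\gz(N)
 \ge\frac\beta{2\pi}\log\frac hL-(C_6+1)k
 \ge\sqrt{\frac\nu\pi}\,\gL-Ck.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Take $\gamma:=3$ and $R:=r_n$. Then \eqref{t1} follows from
Lemma~\ref{Lupper}(i), Lemma~\ref{Llower}(i) and \eqref{reduce}. For the
mean, we always have $|\gd_n^\pm|=O(n)$, and by \eqref{T} we have
$|\gd_n^\pm|=O(\gL)$ outside an event of probability $R^{-3}$. The
exceptional event in \eqref{t1} thus contributes
$O(\gL e^{-k}+nR^{-3})=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
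Again take $\gamma:=3$. By Lemma~\ref{Llower}(i) and \eqref{reduce},
\eqref{t2a} fails for a given $n$ with probability $O(n^{-3/2})$. The
Borel--Cantelli lemma shows that it holds for all large $n$.

Next, $\sum_{i\ge2}e^{-\psi(2^i)}<\infty$. Hence, almost surely, the events
in Lemma~\ref{Lupper}(ii), Lemma~\ref{Llower}(ii) and \eqref{reduce} occur
for $R=2^i$ for all large $i$. For these $R$,
\begin{equation*}
 \max_{R\le r_n\le2R}\gd_n^\pm=\sqrt{2/\pi}\,\log R+O(\psi(R)).
\end{equation*}
This gives \eqref{t2b} and the upper limit in \eqref{t2c}. The lower limit is
at least $\sqrt{1/\pi}$ by \eqref{t2a}. It is at most $\sqrt{1/\pi}$ by
\eqref{t1} and the Borel--Cantelli lemma along the sequence $n=4^i$.
\end{proof}

\section{Examples}\label{S:ex}

\begin{example}
The difference between the outradius and the inradius of $A_n$ is
$\gd_n^++\gd_n^-$. Since $\log r_n=\frac12\log n+O(1)$, Theorem~\ref{T1}
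gives
\begin{equation*}
 \E(\gd_n^++\gd_n^-)\sim\frac{\log n}{\sqrt\pi}\approx0.564\log n.
\end{equation*}
Friedrich and Levine \cite{FL} simulated this quantity, and fitted a slope of
about $0.53$ against $\log n$.
\end{example}

\begin{example}
Let $t(z)$ be the time at which the site $z$ is occupied. Then
$r_{t(z)}-|z|$ measures how late $z$ joins the cluster; compare the lateness
function in \cite{JLS3}. We have
$\max_{j\le n}\gd_j^+=\max_{z\in A_n}(|z|-r_{t(z)})$, and a site $z$ is
vacant at time $j$ exactly when $t(z)>j$. Apply \eqref{t2b} with $r_n$ close
to $R/2$ and to $2R$. It follows that almost surely, for both signs,
\begin{equation*}
 \max_{|z|\le R}\pm\bigl(r_{t(z)}-|z|\bigr)
 =\sqrt{2/\pi}\,\log R+O(\psi(R)).
\end{equation*}
\end{example}

\section{Further comments}\label{S:further}

The comments in this section are informal.

The decomposition \eqref{M} shows which particles are responsible for the
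fluctuations. By \eqref{square}, those that settle at a distance between $y$
and $2y$ below the final boundary contribute about $(\log2)/(2\pi)$ to the
variance of the height at a point, whatever the value of $y$. Their
contribution is nearly constant along arcs shorter than $y$. The total
variance is thus about $(\log r)/(2\pi)$, and the heights resemble a branching
random walk. A single boundary has about $r$ points, and the boundaries up to
a given time have about $r^2$ points together. For $r^\nu$ points, the
Gaussian tail predicts the maximum
\begin{equation*}
 \sqrt{2\log r^\nu\cdot\frac{\log r}{2\pi}}=\sqrt{\frac\nu\pi}\,\log r,
\end{equation*}
which explains the two constants in \eqref{t2c}.

The same equal division of the variance among scales occurs in a P\'olya urn
whose second eigenvalue has real part half the largest one, see
\cite[Section 8]{Janson}. In dimensions three and higher, the sum over the
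scales converges and is dominated by the last particles. The leading constant
should then depend on the lattice, and our method does not determine it.

Finally, the error term $\psi(r)$ enters in several places. The estimates for
holes and tentacles of size $m$ give probabilities of order
$\exp(-cm^2/\log m)$, and we need these to be small for all sites at once.
Likewise, the scales below $L$ have total variance of order $\log\log r$, and
we control them by a union bound. A determination of the second order term
would have to treat these small scales only near the few points where the
smoothed height is almost extreme.

\end{document}
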